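\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\less}{\lessapprox}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator*{\avg}{avg}

\title{Sharp Mizohata--Takeuchi-type estimates for $C^2$ hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal power loss in the local Mizohata--Takeuchi inequality for a generic compact $C^2$ hypersurface in $\R^n$, with no convexity assumption. The exponent depends only on the signatures of the second fundamental form, and it is one of $\frac{n-1}{n+1}$, $\frac{n-2}{n-1}$, $\frac{n-1}{n}$ and $1$. The upper bound holds for every hypersurface. Its main ingredient is a weighted broad estimate for nondegenerate hypersurfaces of any signature. The lower bound shows in particular that the trivial exponent $1$ cannot be improved for general $C^2$ hypersurfaces when $n\geq3$.
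\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq2$, and let $\Sigma\subset\R^n$ be a compact $C^2$ hypersurface, possibly with boundary. Its extension operator is
\[
Eg(x)=\int_\Sigma e^{2\pi ix\cdot\zeta}g(\zeta)\,d\sigma(\zeta).
\]
For a nonnegative Borel weight $w$ and a line $\ell$, put $Xw(\ell)=\int_\ell w$. Let $C_\Sigma(R)$ be the best constant in
\[
\int_{B_R}|Eg|^2w\leq C_\Sigma(R)\,\sup_\ell Xw(\ell)\,\|g\|_2^2,
\qquad\text{and set}\qquad
\alpha(\Sigma)=\limsup_{R\to\infty}\frac{\log C_\Sigma(R)}{\log R}.
\]
Call a quadratic form \emph{Lorentzian} if it is nondegenerate and indefinite, and all but one of its eigenvalues have the same sign. In terms of the second fundamental form $\mathrm{II}_\zeta$ at $\zeta\in\Sigma$, define
\[
\beta(\zeta)=
\begin{cases}
\frac{n-1}{n+1}&\text{if $\mathrm{II}_\zeta$ is definite},\\[2pt]
\frac{n-2}{n-1}&\text{if $\mathrm{II}_\zeta$ is Lorentzian},\\[2pt]
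\frac{n-1}{n}&\text{if $\mathrm{II}_\zeta$ is semidefinite with a one-dimensional kernel},\\[2pt]
1&\text{otherwise}.
\end{cases}
\]
The last case occurs exactly when $\mathrm{II}_\zeta$ vanishes on a two-dimensional subspace. Put $\beta(\Sigma)=\max_\zeta\beta(\zeta)$. We write $\ell\perp\supp g$ if $\ell$ is parallel to the normal to $\Sigma$ at a point of $\supp g$.

\begin{theorem}\label{thm:main}
\textup{(a)} For every compact $C^2$ hypersurface $\Sigma\subset\R^n$ and every $\eps>0$, there is $C_{\Sigma,\eps}$ such that
\[
\int_{B_R}|Eg|^2w\leq C_{\Sigma,\eps}R^{\beta(\Sigma)+\eps}\sup_{\ell\perp\supp g}Xw(\ell)\,\|g\|_2^2
\]
for all $R\geq1$, $w\geq0$ and $g\in L^2(\Sigma)$. In particular, $\alpha(\Sigma)\leq\beta(\Sigma)$.

\textup{(b)} Let $\mathcal M$ be a compact smooth $(n-1)$-manifold, possibly with boundary. The $C^2$ embeddings of $\mathcal M$ in $\R^n$ whose images satisfy $\alpha(\Sigma)=\beta(\Sigma)$ form a residual set in the $C^2$ topology.
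\end{theorem}

The Mizohata--Takeuchi conjecture (see \cite{BRV,CIW}) predicted that $C_\Sigma(R)$ is bounded, and its local form predicted that $\alpha(\Sigma)=0$. The first statement was disproved by Cairo \cite{Ca}. The second was disproved by Cairo and Zhang \cite{CZ}, who showed that every $C^k$ hypersurface has arbitrarily small $C^k$ perturbations with $\alpha\geq\frac{n-1}{n-1+k}$. Fenves \cite{Fe} gave another proof and showed that this bound is generic. Cairo, Fenves, Kova\v c, Oliveira, Zakharov and Zhang \cite{CFKOZZ} then obtained a small positive lower bound for $\alpha$ on every $C^{2,\gamma}$ hypersurface with nonzero second fundamental form at some point. What remains is to find the size of the loss.

The trace inequality gives $\alpha\leq1$ for every $\Sigma$, and the exponent $1/2$ in the plane is classical; see \cite[Section 1]{CIW}. Carbery, Iliopoulou and Wang \cite[Theorem 1.2]{CIW} proved that $\alpha\leq\frac{n-1}{n+1}$ when $\mathrm{II}$ is everywhere definite. The definite case of Theorem \ref{thm:main} is therefore due to \cite{CIW,CZ,Fe}. Kim and Wang \cite{KW} proved that $\alpha\leq1/2$ for the hyperbolic paraboloid $\mathbb H\subset\R^3$. Their argument uses the anisotropic symmetries of $\mathbb H$ and is confined to dimension three.

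Theorem \ref{thm:main} extends the bound of \cite{KW} to every negatively curved $C^2$ surface in $\R^3$ and shows that it is optimal in that class. It also gives the optimal counterpart in each higher dimension. For $n\geq4$, this is strictly larger than the exponent of \cite{CIW}. As another example, a generic closed surface in $\R^3$ has no point where $\mathrm{II}=0$. If it is connected, it thus has $\alpha=1/2$ when its curvature is everywhere positive and $\alpha=2/3$ otherwise.

To our knowledge, no hypersurface with $\alpha>\frac{n-1}{n+1}$ was known before. Our examples also exist with more regularity.

\begin{theorem}\label{thm:Ck}
Let $k\geq2$ and $z\geq1$ be integers. A compact smooth hypersurface that contains a flat $z$-dimensional disc has arbitrarily small $C^k$ perturbations $\Sigma$ with $\alpha(\Sigma)\geq\min(1,z/k)$.
\end{theorem}

Taking $z=n-1$ raises the lower bound for the class of all $C^k$ hypersurfaces from $\frac{n-1}{n-1+k}$ to $\min(1,\frac{n-1}{k})$, which is optimal for $k\leq n-1$. Moreover, for every $k$ there is a $C^k$ hypersurface in $\R^{2k+1}$ with nonvanishing Gaussian curvature and $\alpha=1$. These results do not determine $\alpha$ for an individual surface such as $\mathbb H$, and our perturbations need not preserve convexity at degenerate points.

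The hardest upper bound is the Lorentzian one. We deduce it from an estimate valid in every signature. Put $d=n-1$, and let $M$ be a diagonal $d\times d$ matrix with entries in $\{0,\pm1\}$. For $0<\eps_0\leq1/2$, let $\F(M,\eps_0)$ consist of the functions $\phi\in C^2([0,1]^d)$ with
\[
\phi(0)=0,\qquad\nabla\phi(0)=0,\qquad\|D^2\phi-M\|\leq\eps_0.
\]
Given such a $\phi$ and a dyadic $N\geq1$, call $f\in L^2(\R^n)$ \emph{$N$-admissible} if $\widehat f$ vanishes outside $\{(\xi,s):\xi\in[0,1)^d,\ |s-\phi(\xi)|\leq N^{-2}\}$. For dyadic $r\leq N$, let $\Theta(r)$ be the partition of $[0,1)^d$ into cubes of side $1/r$. For $\theta\in\Theta(r)$, define $f_\theta$ by $\widehat{f_\theta}=\widehat f\,1_{\theta\times\R}$, and let $T_\theta$ be the dual $r\times\dots\times r\times r^2$ tube. Suppressing the dependence on $f$, we write
\[
[w]_{q,r}=\max_{\substack{\theta\in\Theta(r)\\ f_\theta\neq0}}\ \sup_{T\parallel T_\theta}\Big(\frac1{|T|}\int_Tw^q\Big)^{1/q},
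\]
where $T$ runs over the translates of $T_\theta$. The broad function $\Br^{K,A}f(x)$ is, roughly, the largest value of $|f_\tau(x)|^2$, $\tau\in\Theta(K)$, that is left after the cubes near $A$ optimally chosen hyperplanes are discarded. Exact definitions are in Section \ref{sec:caps}.

\begin{theorem}\label{thm:broad}
Let $d\geq2$ and let $M$ be invertible. For every $\eta>0$ there is an integer $A$ with the following property. For every dyadic $K\geq2$ there are $\eps_0,C>0$ such that
\begin{equation}\label{eq:broad}
\int_{\R^n}(\Br^{K,A}f)\,w\leq CN^\eta[w]_{d,N}\|f\|_2^2
\end{equation}
whenever $\phi\in\F(M,\eps_0)$, $N\geq K$, $f$ is $N$-admissible and $w\geq0$.
\end{theorem}

This is a weighted form of refined $\ell^2$ decoupling for the broad part of $f$, at the exponent $p=\frac{2(n-1)}{n-2}$. When $n=3$ we have $p=4$, as in the bilinear refined decoupling theorem for $\mathbb H$ of Demeter and Wu \cite[Theorem 1.10]{DW}. That theorem is the main input in \cite{KW}, and its extension to higher dimensions is raised as a problem in \cite{DW}. We do not claim that our exponent is the largest possible when $n\geq4$.

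The obstacle to \eqref{eq:broad} is that a function which is broad at the top scale may concentrate along null directions at finer scales. We follow its square functions through all scales, applying the Loomis--Whitney inequality at each step as in \cite{Gu15}. The new observation is that at a narrow step the Loomis--Whitney exponent improves from $\frac{d+1}{d}$ to $\frac d{d-1}$. The deficit from the broad steps is recovered by comparing a scale with its square, an idea that goes back to Bourgain and Demeter \cite{BD15}.

For the lower bounds we use positive definite weights, following \cite{Ca}, built from random progressions of high rank, following \cite{CZ}. Our progressions are different. We start with lattice points lying exactly on a quadric, expand them in digits, and move the generator of length $\delta$ by a random vector of length slightly less than $\delta^k$. This removes the concentration of the weight on lines, while a small $C^k$ perturbation of the quadric still passes through all the points.

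Section \ref{sec:caps} contains the definitions and a local orthogonality lemma. In Section \ref{sec:weighted} we deduce a linear weighted $L^2$ estimate from Theorem \ref{thm:broad}, which is proved in Section \ref{sec:broad}. The examples are constructed in Section \ref{sec:examples}. Theorems \ref{thm:main} and \ref{thm:Ck} are proved in Section \ref{sec:final}.

The notation $A\les B$ means $A\leq CB$, where $C$ depends only on $n$ unless we indicate otherwise, and $A\sim B$ means $A\les B\les A$. The symbol $\avg$ denotes an average with respect to Lebesgue measure.

\section{Caps, tubes and local orthogonality}\label{sec:caps}

Fix $\phi\in\F(M,\eps_0)$ and an $N$-admissible $f$. Let $\n(\xi)=(-\nabla\phi(\xi),1)$. For $\theta=c_\theta+[0,1/r)^d\in\Theta(r)$, define
\[
L_\theta(y,t)=r(y,0)+r^2t\,\n(c_\theta),\qquad T_\theta=L_\theta\big([0,1)^n\big).
\]
The translates of $T_\theta$ by $L_\theta\Z^n$ form a tiling $\T_\theta$ of $\R^n$. If $\theta'\in\Theta(r')$ and $\theta'\subset\theta$, then $\|L_{\theta'}^{-1}L_\theta\|\les r/r'$. Set
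\[
\omega(x)=(1+|x|)^{-10n},\qquad\omega_\theta=|T_\theta|^{-1}\omega\circ L_\theta^{-1},\qquad e_\theta=|f_\theta|^2*\omega_\theta.
\]
The usual reproducing formula for $f_\theta$ and the form of $\omega$ give
\begin{equation}\label{eq:const}
|f_\theta|^2\les e_\theta,\qquad\int e_\theta\sim\|f_\theta\|_2^2,\qquad e_\theta(x+L_\theta y)\leq(1+|y|)^{10n}e_\theta(x).
\end{equation}
The last inequality holds for any nonnegative function convolved with $\omega_\theta$. Summing over tiles, we obtain
\begin{equation}\label{eq:top}
\int e_\theta w\les\sup_{T\parallel T_\theta}\big(\avg_Tw\big)\,\|f_\theta\|_2^2.
\end{equation}

Suppose that $rK\leq N$. The \emph{children} of $\theta$ are its subcubes in $\Theta(rK)$. A child is \emph{near} an affine subspace $V\subset\R^d$ if its distance from $V$ is at most $(rK)^{-1}$. Following Guth \cite{Gu18}, let
\[
\Br_\theta^{K,A}f(x)=\min_{V_1,\dots,V_A}\ \max_{\tau}\ e_\tau(x),
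\]
where the $V_a$ are hyperplanes and $\tau$ runs over the children near none of them. An empty maximum is zero. We omit the subscript when $\theta=[0,1)^d$. By \eqref{eq:const}, this function varies by a bounded factor on each tile of $\T_\theta$ and on each cube of side $rK$.

These objects are compatible with parabolic rescaling. The function
\[
\phi_\theta(\xi)=r^2\big(\phi(c_\theta+\xi/r)-\phi(c_\theta)-\nabla\phi(c_\theta)\cdot\xi/r\big)
\]
belongs to $\F(M,\eps_0)$, and a modulation of $f_\theta\circ L_\theta$ is $(N/r)$-admissible for $\phi_\theta$. The linear map attached to the rescaled copy of $\theta'\subset\theta$ is $L_\theta^{-1}L_{\theta'}$. Hence tubes, local averages and broad functions correspond under $L_\theta$.

For a collection $\CC$ of cubes, write $f_\CC=\sum_{\tau\in\CC}f_\tau$.

\begin{lemma}\label{lem:orth}
Let $r\leq r'\leq N$ and $\theta\in\Theta(r)$, and let $\CC\subset\Theta(r')$ consist of subcubes of $\theta$. Let $W\subset\R^d$ be a subspace. Suppose that each ball of radius $1/r'$ in $W$ contains the orthogonal projection of $c_\tau$ for at most $\mu$ cubes $\tau\in\CC$. Then
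\[
\avg_{y\in W,\ |y|\leq r'}\big(|f_\CC|^2*\omega_\theta\big)\big(x+(y,0)\big)\les\mu\sum_{\tau\in\CC}e_\tau(x)\qquad(x\in\R^n).
\]
\end{lemma}

\begin{proof}
By rescaling we may assume that $r=1$, so that $\omega_\theta=\omega$. Let $\psi$ be a Schwartz function on $W$ with compactly supported Fourier transform and $|\psi|\geq1$ on the unit ball. For fixed $x'$, the functions $y\mapsto f_\tau(x'+(y,0))\psi(y/r')$ have Fourier supports with overlap $O(\mu)$. Plancherel's theorem and \eqref{eq:const} give
\[
\avg_{y\in W,\ |y|\leq r'}|f_\CC(x'+(y,0))|^2\les\mu\sum_{\tau\in\CC}e_\tau(x)\qquad\text{if }|x'-x|\leq2r'.
\]
This handles the part of $\omega$ on $B(0,2r')$. If $|y|\leq r'$ and $|u+(y,0)|>2r'$, then
\[
\omega(u+(y,0))\les(r')^{-10n}\omega(u/r')\les(r')^{d+2-10n}\omega_\tau(u).
\]
Since $|f_\CC|^2\leq(r')^d\sum_{\tau\in\CC}|f_\tau|^2$, the remaining part contributes $O(\sum_{\tau\in\CC}e_\tau(x))$.
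\end{proof}

Taking $W=\{0\}$ and $W=\R^d$ gives, for every cube $Q$ of side comparable to $r'$,
\begin{equation}\label{eq:orth}
e_\theta\les(r'/r)^d\sum_\tau e_\tau,\qquad\avg_Qe_\theta\les\inf_Q\sum_\tau e_\tau,
\end{equation}
where $\tau$ runs over the subcubes of $\theta$ in $\Theta(r')$.

\section{A weighted $L^2$ estimate}\label{sec:weighted}

In this section $M=\operatorname{diag}(1,\dots,1,M_d)$. The three possible values of $M_d$ correspond to the first three cases in the definition of $\beta$. We attach parameters to them as follows, assuming $d\geq2$ when $M_d=-1$:
\[
(m,l)=
\begin{cases}
(0,d)&\text{if }M_d=1,\\
(1,d-2)&\text{if }M_d=-1,\\
(1,d-1)&\text{if }M_d=0,
\end{cases}
\qquad q=\frac{l+2}2,\qquad\gamma=\frac{2-m}q.
\]
In each case, $1-\gamma/2$ is the corresponding value of $\beta$.

\begin{theorem}\label{thm:weighted}
For every $\eps>0$ there are $\eps_0,C_\eps>0$ such that
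\[
\int_{\R^n}|f|^2w\leq C_\eps N^{-\gamma+\eps}\max_{1\leq r\leq N}\big(r^{2/q}[w]_{q,r}\big)\|f\|_2^2
\]
whenever $\phi\in\F(M,\eps_0)$, $f$ is $N$-admissible and $w\geq0$.
\end{theorem}

\subsection{Narrow decoupling}
Let $p=2(l+2)/l\in(2,\infty]$, so that $2/p+1/q=1$. The decoupling theorem \cite{BD15} states that, for $l\geq1$,
\[
\Big\|\sum_jF_j\Big\|_{L^p(\R^{l+1})}^2\les_\eps K^\eps\sum_j\|F_j\|_{L^p(\R^{l+1})}^2
\]
if the $\widehat{F_j}$ are supported within $O(K^{-2})$ of boundedly overlapping caps of diameter $O(1/K)$ on the truncated elliptic paraboloid. The next lemma is a standard consequence; compare \cite{BD17}. Below, $Q$ and $Q'$ denote dyadic cubes of side $K^2$, with centers $x_Q$ and $x_{Q'}$, and $\omega_{Q,Q'}=\omega(K^{-2}(x_Q-x_{Q'}))$.

\begin{lemma}\label{lem:narrow}
Suppose that $\eps_0\leq K^{-2}$ and $N\geq K$. If the cubes of $\CC\subset\Theta(K)$ are near one $(l+m)$-plane, then
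\[
\|f_\CC\|_{L^p(Q)}^2\les_\eps K^{m/q+\eps/2}\sum_{\tau\in\CC}\sum_{Q'}\omega_{Q,Q'}\|f_\tau\|_{L^p(Q')}^2.
\]
\end{lemma}

\begin{proof}
If $l=0$, this is Cauchy--Schwarz. Otherwise, multiply each $f_\tau$ by a Schwartz function adapted to $Q$, with modulus at least $1$ on $Q$ and Fourier support in $B(0,K^{-2})$.

Choose an $l$-dimensional subspace $U$, parallel to the given plane, on which $M$ is the identity. Group the cubes according to the cell of side $1/K$ in $U^\perp$ containing the projection of $c_\tau$. There are $O(K^m)$ groups. By interpolation between $L^2$ and $L^\infty$, separating them costs $O(K^{m(1-2/p)})=O(K^{m/q})$ in the squared norm.

For $u\in U$ and $z\in U^\perp$, we have $\phi(u+z)=\frac12|u|^2+\frac12Mz\cdot z+O(K^{-2})$. Within one group, the second term is affine in $z$ up to $O(K^{-2})$. After an affine change of variables, the Fourier support therefore lies within $O(K^{-2})$ of a cylinder over the paraboloid in $U\times\R$. The decoupling theorem and Minkowski's inequality separate the cubes in the group. The rapid decay of the cutoff gives the stated sum over $Q'$.
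\end{proof}

\subsection{Broad--narrow reduction: proof of Theorem \ref{thm:weighted}}
We use the broad--narrow method of \cite{BG}, and iterate decoupling in the manner of \cite{GIOW}. When $M_d=-1$, let $A$ be given by Theorem \ref{thm:broad} with $\eta=\eps$. Let $K$ be a large dyadic number, and take $\eps_0\leq K^{-2}$ small enough for that theorem to apply. For $N\geq K^2$, put
\[
\|w\|_*=\max_{K^2\leq r\leq N}r^{2/q}[w]_{q,r}.
\]
Let $C(N)$ be the best constant, uniform over $\F(M,\eps_0)$, in $\int|f|^2w\leq C(N)\|w\|_*\|f\|_2^2$. By \eqref{eq:const} and \eqref{eq:top}, $C(N)\les N^d$. The same bounds prove the theorem for $N<K^2$.

Let $N\geq K^3$. If $M_d\neq-1$, then $l+m=d$ and Lemma \ref{lem:narrow} applies to $f$ itself. If $M_d=-1$, then $l+m=d-1$. In that case, for each $Q$ choose hyperplanes attaining the minimum in $\Br^{K,A}f(x_Q)$. Divide the cubes near them into collections $\CC_1,\dots,\CC_A$, each near one hyperplane. By \eqref{eq:const},
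\[
|f|^2\les_A\sum_a|f_{\CC_a}|^2+C_K\Br^{K,A}f\qquad\text{on }Q.
\]
In all cases, H\"older's inequality and Lemma \ref{lem:narrow} give
\begin{equation}\label{eq:bn}
\int|f|^2w\les_\eps K^{m/q+\eps/2}\sum_{\tau\in\Theta(K)}\sum_{Q'}a_{Q'}\|f_\tau\|_{L^p(Q')}^2+C_K\int(\Br^{K,A}f)\,w,
\end{equation}
where $a_{Q'}=\sum_Q\omega_{Q,Q'}\|w\|_{L^q(Q)}$. The last term is present only when $M_d=-1$.

By duality on each $Q'$, there are weights $w_\tau$ such that
\[
\|w_\tau\|_{L^q(Q')}=a_{Q'},\qquad\sum_{Q'}a_{Q'}\|f_\tau\|_{L^p(Q')}^2\les\int|f_\tau|^2w_\tau.
\]
Let $\theta\in\Theta(r)$ with $r\geq K^2$, and let $T\parallel T_\theta$. The union $T^*$ of the cubes $Q'$ meeting $T$ is covered by $O(1)$ translates of $T_\theta$. By Jensen's inequality,
\[
\int_Tw_\tau^q\les\sum_{\nu\in\Z^n}\omega(\nu)\int_{T^*+K^2\nu}w^q\les\sup_{T'\parallel T_\theta}\int_{T'}w^q.
\]
Rescaling by $L_\tau$ turns the scale $r$ into $r/K$. The rescaled weight thus has norm $\|w_\tau\circ L_\tau\|_*\les K^{-2/q}\|w\|_*$, and so
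\[
\int|f_\tau|^2w_\tau\les K^{-2/q}C(N/K)\|w\|_*\|f_\tau\|_2^2.
\]

In the last term of \eqref{eq:bn}, we may replace $w$ by the function $\bar w$ obtained by averaging it on dyadic unit cubes. Here $d=2q$ and $\gamma=1/q$. Since $\|\bar w\|_\infty\les_K\|w\|_*$,
\[
[\bar w]_{d,N}\leq\|\bar w\|_\infty^{1/2}[\bar w]_{q,N}^{1/2}\les_KN^{-\gamma}\|w\|_*.
\]
Applying Theorem \ref{thm:broad} and summing in $\tau$ by Plancherel's theorem, we arrive at
\[
C(N)\leq C_\eps K^{-\gamma+\eps/2}C(N/K)+C_{\eps,K}N^{-\gamma+\eps}.
\]
The constant $C_\eps$ does not depend on $K$. Choose $K$ so that $C_\eps K^{-\eps/2}\leq1/2$. Induction on $N$ gives $C(N)\les_\eps N^{-\gamma+\eps}$. This proves Theorem \ref{thm:weighted}, given Theorem \ref{thm:broad}.

\section{Proof of the broad estimate: Theorem \ref{thm:broad}}\label{sec:broad}

By \eqref{eq:top} and \eqref{eq:orth}, the theorem holds for $\eta=d$. Repeated application of the following proposition makes $\eta$ arbitrarily small.

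\begin{proposition}\label{prop:improve}
Suppose that the conclusion of Theorem \ref{thm:broad} holds for some $\eta>0$, and let $s=\lceil4n/\eta\rceil$. Then it holds for $\eta(1-2^{-s-2})$.
\end{proposition}

Let $A$ be the integer supplied by the hypothesis. Choose $\eps>0$ small in terms of $n$ and $\eta$, and put $I=\lceil4ns/\eps\rceil$. We shall prove the new estimate with $2^I$ hyperplanes. Given $K$, choose a dyadic $P$ that is large in terms of $n,A,I,\eps,K$. Finally, choose $\eps_0$ small in terms of all these parameters, so that in particular the hypothesis applies with $P$ in place of $K$.

In this section, the constants in $\les$ may depend on $n,A,I,K$, but not on $P$ or $N$. We write $a\less b$ if $a\leq C'N^{C\eps}b$, where $C$ depends only on $n$ and $C'$ may depend on all the fixed parameters, including $P$.

Decreasing $N$ by a factor of at most $P$, we may assume that $N=P^J$. We may also assume that $J\geq2^s$, since otherwise the case $\eta=d$ suffices. As $P$ is large, factors of the form $(C\log P)^{IJ}$ with $C\les1$ are at most $N^\eps$.

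Write $h=\Br^{K,2^I}f$. It suffices to show that every measurable set $\Omega$ satisfies
\begin{equation}\label{eq:goal}
\int_\Omega h\less N^{\eta(1-2^{-s-1})}\lambda^{1/d}\|f\|_2^2,\qquad\lambda=[1_\Omega]_{1,N}.
\end{equation}
Indeed, after averaging $w$ on unit cubes we have $\|w\|_\infty\les N^2[w]_{d,N}$. For $\Omega=\{w>t\}$ we have $\lambda^{1/d}\leq\min(1,[w]_{d,N}/t)$. Integration in $t$ then costs only $O(\log N)$.

\subsection{Square functions and pigeonholing}
For $\theta\in\Theta(P^k)$, set $b_\theta=\Br_\theta^{P,A}f$ if $k<J$, and $b_\theta=e_\theta$ if $k=J$. For $\sigma\in\Theta(P)$ and $1\leq k\leq J$, define
\[
S_k^\sigma=\sum_{j=k}^J\ \sum_{\substack{\theta\in\Theta(P^j)\\ \theta\subset\sigma}}e_\theta,
\qquad
\B_k^\sigma=\sum_{\substack{\theta\in\Theta(P^k)\\ \theta\subset\sigma}}b_\theta.
\]
Then $\B_k^\sigma\leq S_k^\sigma$. By \eqref{eq:orth}, for $k<J$ and every cube $Q$ of side comparable to $P^{k+1}$,
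\begin{equation}\label{eq:S1}
S_{k+1}^\sigma\leq S_k^\sigma\les P^dS_{k+1}^\sigma,\qquad\avg_QS_k^\sigma\les\inf_QS_{k+1}^\sigma.
\end{equation}
The normals over $\sigma$ differ by $O(1/P)$, and $P^{k+1}\leq P^{2k}$. Hence \eqref{eq:const} gives
\begin{equation}\label{eq:S2}
S_k^\sigma\big(x+y+t\,\n(c_\sigma)\big)\sim S_k^\sigma(x)\qquad\text{if }|y|\les P^k,\ |t|\les P^{k+1}.
\end{equation}
We say that $(\sigma,k)$ is \emph{broad} at $x$ if $\B_k^\sigma(x)\geq P^{-2d-1}S_k^\sigma(x)$, and \emph{narrow} otherwise. The pair $(\sigma,J)$ is always broad.

By \eqref{eq:top}, the points where $h\leq\sum_{\theta\in\Theta(N)}e_\theta$ contribute $O(\lambda\|f\|_2^2)$ to \eqref{eq:goal}. Remove them from $\Omega$.

For each remaining $x$, choose $\sigma_1,\dots,\sigma_I\in\Theta(P)$ successively as follows. For every nonempty set of at most $d$ previously chosen corners $c_{\sigma_j}$, take a hyperplane containing it. There are at most $2^I$ of these hyperplanes, so some $\tau\in\Theta(K)$ near none of them has $e_\tau(x)\geq h(x)$. By \eqref{eq:orth}, we can choose $\sigma_i\subset\tau$ with $e_{\sigma_i}(x)\gtrsim P^{-2d}h(x)$.

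Any $n$ of the chosen corners span a simplex of volume at least $K^{-d}/d!$. Since $\nabla\phi(\xi)=M\xi+O(\eps_0)$ and $|\det M|=1$, it follows that
\begin{equation}\label{eq:trans}
|\det(\n(\xi_1),\dots,\n(\xi_n))|\gtrsim1
\end{equation}
whenever $\xi_1,\dots,\xi_n$ lie in distinct cubes $\sigma_i$.

From now on we write $i$ in place of $\sigma_i$. Let $u_{i,k}$ be the dyadic number with
\begin{equation}\label{eq:u}
u_{i,k}h(x)\leq S_k^i(x)<2u_{i,k}h(x),
\end{equation}
and put $\rho_{i,k}=u_{i,k+1}/u_{i,k}$. Then
\[
u_{i,1}\gtrsim P^{-2d},\qquad u_{i,J}\leq1,\qquad P^{-n}\leq\rho_{i,k}\leq1.
\]
The number of possibilities for the cubes $\sigma_i$, the numbers $u_{i,k}$ and the set of broad pairs is therefore at most $P^{dI}(C\log N)^I(C\log P)^{IJ}\less1$. By partitioning $\Omega$, we may assume that all these data are the same for every $x\in\Omega$.

\subsection{An improved Loomis--Whitney step}
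Let $\Omega_k$ be the union of the dyadic cubes of side $P^k$ that meet $\Omega$. Put
\[
p_{i,k}=\frac{d+1}d\ \text{ if $(i,k)$ is broad},\qquad p_{i,k}=\frac d{d-1}\ \text{ if $(i,k)$ is narrow}.
\]

\begin{lemma}\label{lem:LW}
Let $1\leq k<J$, let $Q$ be a dyadic cube of side $P^{k+1}$, and let $\mathcal I$ be a set of $n$ indices. Then
\[
|\Omega_k\cap Q|\les|Q|\max_{i\in\mathcal I}\rho_{i,k}^{p_{i,k}}.
\]
\end{lemma}

\begin{proof}
Relabel the indices as $0,\dots,d$. Write $\rho_i=\rho_{i,k}$, $\n_i=\n(c_{\sigma_i})$, $U_i=S_{k+1}^i(x_Q)$ and $Y=\Omega_k\cap Q$. We measure sets in the coordinates $z$ given by $x=x_Q+P^{k+1}\sum_iz_i\n_i$. By \eqref{eq:trans}, $Q$ then has measure comparable to $1$ and lies in a box $Q^*=[-C,C]^n$. Let $\pi_i$ be the projection that deletes $z_i$.

By \eqref{eq:S2} and \eqref{eq:u}, we have $S_k^i\gtrsim U_i/\rho_i$ on $Q^*\cap\pi_i^{-1}\pi_iY$. Hence \eqref{eq:S1} gives $|\pi_iY|\les\rho_i$. The Loomis--Whitney inequality $|Y|\leq\prod_i|\pi_iY|^{1/d}$ proves the lemma if all the pairs $(i,k)$ are broad.

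Suppose instead that one of them, say $(0,k)$, is narrow. For each $\theta\in\Theta(P^k)$ in $\sigma_0$, choose hyperplanes attaining the minimum in $b_\theta(x_Q)$. Divide the children near them into at most $A$ collections $\CC$, each near one hyperplane. Applying Lemma \ref{lem:orth} with $W=\{0\}$ to the other children, we get
\[
e_\theta\les\sum_\CC|f_\CC|^2*\omega_\theta+P^{2d}b_\theta\qquad\text{on }Q.
\]
Sum in $\theta$. On $\Omega$, narrowness gives $P^{2d}\B_k^0\leq P^{-1}S_k^0$, which can be absorbed. Thus
\begin{equation}\label{eq:narrowpart}
U_0/\rho_0\les S_k^0\les U_0+\sum_\theta\sum_\CC|f_\CC|^2*\omega_\theta
\end{equation}
on $\Omega\cap Q$. By local constancy, the same holds on $Y$.

For $1\leq a\leq d$, let $W_a$ be the span of the vectors $\n_i-\n_0$ with $i\neq a$, regarded as a hyperplane in $\R^d$. By \eqref{eq:trans}, the unit normals of $W_1,\dots,W_d$ have determinant of size $\gtrsim1$. So every hyperplane $V\subset\R^d$ makes an angle $\gtrsim1$ with one of these normals. Assign each collection $\CC$ to such an index $a$. Then $\CC$ satisfies the hypothesis of Lemma \ref{lem:orth} with $W=W_a$ and $\mu\les1$.

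Let $F_a$ be $U_0$ plus the terms of \eqref{eq:narrowpart} assigned to $a$. Then $Y$ is covered by sets $Y_1,\dots,Y_d\subset Y$ with $F_a\gtrsim U_0/\rho_0$ on $Y_a$. The slices $\{z_a=c\}$ are invariant under translation by $W_a\times\{0\}$. Lemma \ref{lem:orth} and Fubini's theorem therefore give
\[
\int_{Q^*\cap\{z_a=c\}}F_a\les U_0\qquad\text{for every }c.
\]
The function $F_a$ also satisfies \eqref{eq:S2} with the vector $\n_0$. Consequently, each slice $Y_{a,c}=Y_a\cap\{z_a=c\}$ has $|\pi_0Y_{a,c}|\les\rho_0$, in $(d-1)$-dimensional measure.

Apply the Loomis--Whitney inequality in each $d$-dimensional slice, and then H\"older's inequality in $c$ to the $d-1$ factors with $i\neq0,a$:
\[
|Y_a|\les\rho_0^{\frac1{d-1}}\int\prod_{i\neq0,a}|\pi_iY_{a,c}|^{\frac1{d-1}}\,dc
\leq\rho_0^{\frac1{d-1}}\prod_{i\neq0,a}|\pi_iY|^{\frac1{d-1}}
\les\max_i\rho_i^{\frac d{d-1}}.
\]
This suffices, since $\rho_i\leq1$ and $p_{i,k}\leq\frac d{d-1}$.
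\end{proof}

Let $\delta_j$ be the supremum of $|\Omega\cap Q|/|Q|$ over dyadic cubes of side $P^j$. It is nonincreasing in $j$. Let $\kappa_k$ be the $n$th smallest of the $I$ numbers $\rho_{i,k}^{p_{i,k}}$. Lemma \ref{lem:LW} gives $\delta_{k+1}\les\kappa_k\delta_k$.

For each $k$, at most $d$ indices satisfy $\rho_{i,k}^{p_{i,k}}<\kappa_k$. So for at least $I/2$ indices, this happens for at most $2dJ/I\leq\eps J$ values of $k$. Call these indices \emph{good}. At the exceptional values of $k$ we still have $\kappa_k\leq P^{2n}\rho_{i,k}^{p_{i,k}}$. Define
\[
G_i(j)=\prod_{k<j}\rho_{i,k}^{-1}=\frac{u_{i,1}}{u_{i,j}},\qquad D_i(j)=\prod_{\substack{k<j\\(i,k)\text{ broad}}}\rho_{i,k}^{-1}.
\]
Since $\frac d{d-1}-\frac{d+1}d\leq\frac1d$, every good $i$ satisfies
\begin{equation}\label{eq:density}
\delta_j\less\prod_{k<j}\rho_{i,k}^{p_{i,k}}\leq G_i(j)^{-\frac d{d-1}}D_i(j)^{\frac1d}\qquad(1\leq j\leq J).
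\end{equation}

\subsection{Heavy tubes}
We next remove the factor $D_i(j)^{1/d}$ by passing from cubes to tubes at a suitable scale. Let $J_0=\lfloor2^{-s}J\rfloor$. The quantity $j^{-1}\log_PD_i(j)$ lies in $[0,n]$, so it decreases by at most $n/s$ in one of any $s$ successive doublings of $j$. Hence there is $a_i\in\{J_0,2J_0,\dots,2^{s-1}J_0\}$ such that
\begin{equation}\label{eq:double}
D_i(2a_i)\geq D_i(a_i)^2P^{-\eta a_i/2}.
\end{equation}
Let $j_i$ be the least $j\geq a_i$ for which $(i,j)$ is broad. Then $D_i(j_i)=D_i(a_i)$. Put
\[
t_i=G_i(j_i)^{-\frac d{d-1}}P^{\eta a_i/2}.
\]
Let $Z\geq1$ be a parameter. For $\theta\in\Theta(P^{j_i})$ in $\sigma_i$, call a tile $T\in\T_\theta$ \emph{heavy} if $|T\cap\Omega|>Zt_i|T|$, and \emph{light} otherwise. Restricting each $b_\theta$ to its heavy and light tiles gives a decomposition $\B_{j_i}^i=\B_{\mathrm{hv}}^i+\B_{\mathrm{lt}}^i$.

\begin{lemma}\label{lem:heavy}
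Let $\Omega'$ be the set of points of $\Omega$ at which $\B_{\mathrm{hv}}^i>\B_{\mathrm{lt}}^i$ for every good $i$. There is a choice of $Z\less1$ for which $\int_{\Omega'}h\leq\frac12\int_\Omega h$.
\end{lemma}

\begin{proof}
Suppose first that $j_i\geq2a_i$ for some good $i$. Then $D_i(2a_i)=D_i(a_i)$, so \eqref{eq:double} gives $D_i(j_i)\leq P^{\eta a_i/2}$. By \eqref{eq:density}, $\delta_{j_i}\less t_i$. Each tile $T$ is covered by dyadic cubes of side $P^{j_i}$ with total volume $O(|T|)$. For a suitable $Z\less1$, there are thus no heavy tiles for this index, and $\Omega'$ is empty.

Now suppose that $j_i<2a_i$ for every good $i$. There are at least $2ns/\eps$ good indices. Hence there is a set $\mathcal I$ of $n$ good indices with a common value $a_i=a$, whose values $j_i$ lie in an interval of length $\eps J$. Put $j=\max_{i\in\mathcal I}j_i$.

We use the multilinear Kakeya inequality of \cite{BCT}, in the endpoint form of \cite{Gu10}. It states that
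\[
\int_{\R^n}\prod_{i=1}^n\Big(\sum_{\ell\in\mathcal L_i}c_\ell1_{N_r(\ell)}\Big)^{1/d}\les r^n\prod_{i=1}^n\Big(\sum_{\ell\in\mathcal L_i}c_\ell\Big)^{1/d}
\]
for nonnegative coefficients $c_\ell$ and families of lines $\mathcal L_i$ that are transverse as in \eqref{eq:trans}. Here $N_r(\ell)$ is the $r$-neighborhood of $\ell$.

Let $Q$ be a dyadic cube of side $P^{2a}\leq N$ that meets $\Omega'$. By \eqref{eq:S2} and \eqref{eq:u} with $k=J$, the function $h$ is comparable to a constant $h_Q$ on $\Omega\cap Q$. For $T\in\T_\theta$, put $c_T=\sup_Tb_\theta$, and set
\[
y_i=\frac1{|Q|u_{i,j_i}h_Q}\int_{3Q}\B_{\mathrm{hv}}^i.
\]
Since $j_i\leq2a\leq2j_i$, each tile for the index $i$ that meets $Q$ has $|T\cap3Q|\gtrsim P^{j_id+2a}$. The sum of $c_T$ over the heavy tiles meeting $Q$ is therefore $\less P^{(2a-j)d}y_iu_{i,j_i}h_Q$.

On $\Omega'\cap Q$ we have $\B_{\mathrm{hv}}^i\gtrsim P^{-2d-1}u_{i,j_i}h_Q$, because $(i,j_i)$ is broad. Apply the Kakeya inequality to the axes of these tiles, with $r\sim P^j$. It bounds the total volume of the dyadic cubes of side $P^j$ that meet $\Omega'\cap Q$, and gives
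\begin{equation}\label{eq:kakeya}
|\Omega'\cap Q|\less\delta_j|Q|\prod_{i\in\mathcal I}y_i^{1/d}\leq|Q|\sum_{i\in\mathcal I}\big(\delta_{j_i}y_i^{1/d}\big)y_i.
\end{equation}
Since $\B_{\mathrm{hv}}^i\leq S_{j_i}^i$, iterating \eqref{eq:S1} and then using \eqref{eq:double} yields
\[
y_i\less\frac{u_{i,2a}}{u_{i,j_i}}\leq\frac{D_i(j_i)}{D_i(2a)}\leq D_i(j_i)^{-1}P^{\eta a/2}.
\]
Together with \eqref{eq:density}, this shows that $\delta_{j_i}y_i^{1/d}\less t_i$. Multiply \eqref{eq:kakeya} by $h_Q$ and sum in $Q$:
\[
\int_{\Omega'}h\less\sum_{i\in\mathcal I}\frac{t_i}{u_{i,j_i}}\int_{\R^n}\B_{\mathrm{hv}}^i.
\]
Finally, $b_\theta\sim c_T$ on $T$, so the definition of a heavy tile gives
\[
\int_{\R^n}\B_{\mathrm{hv}}^i\les\frac1{Zt_i}\int_\Omega\B_{j_i}^i\les\frac{u_{i,j_i}}{Zt_i}\int_\Omega h.
\]
Thus $\int_{\Omega'}h\less Z^{-1}\int_\Omega h$, with constants independent of $Z$. The lemma follows.
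\end{proof}

\subsection{Proof of Proposition \ref{prop:improve}}
At each point of $\Omega\setminus\Omega'$, some good index satisfies $\B_{\mathrm{lt}}^i\geq\frac12P^{-2d-1}u_{i,j_i}h$. Recall that $u_{i,1}\gtrsim P^{-2d}$. Since $h$ is integrable, Lemma \ref{lem:heavy} gives
\[
\int_\Omega h\less\sum_{i\text{ good}}G_i(j_i)\int_\Omega\B_{\mathrm{lt}}^i
\les\sum_{i\text{ good}}G_i(j_i)\sum_{\substack{\theta\in\Theta(P^{j_i})\\ \theta\subset\sigma_i}}\int b_\theta v_\theta,
\]
where
\[
v_\theta=\sum_{T\in\T_\theta\text{ light}}\frac{|T\cap\Omega|}{|T|}1_T\leq Zt_i.
\]
Let $\theta'\in\Theta(N)$ be a subcube of $\theta$ with $f_{\theta'}\neq0$, and let $T'\parallel T_{\theta'}$. The tiles of $\T_\theta$ meeting $T'$ are covered by $O(1)$ translates of $T'$. Hence $\avg_{T'}v_\theta\les\lambda$, and so $\avg_{T'}v_\theta^d\less t_i^{d-1}\lambda$.

If $j_i<J$, we rescale by $L_\theta$ and apply the hypothesis of the proposition. If $j_i=J$, we use \eqref{eq:top}. In both cases,
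\[
\int b_\theta v_\theta\less(N/P^{j_i})^\eta\,t_i^{\frac{d-1}d}\lambda^{\frac1d}\|f_\theta\|_2^2.
\]
Now $G_i(j_i)t_i^{(d-1)/d}\leq P^{\eta a_i/2}$ and $j_i\geq a_i\geq J_0$. Summing in $\theta$ and $i$, we obtain
\[
\int_\Omega h\less N^\eta P^{-\eta J_0/2}\lambda^{1/d}\|f\|_2^2.
\]
Since $P^{J_0}\geq N^{2^{-s}}/P$, this is \eqref{eq:goal}. Proposition \ref{prop:improve} and Theorem \ref{thm:broad} are proved.

\section{Perturbing lattice points}\label{sec:examples}

All our lower bounds come from the following proposition.

\begin{proposition}\label{prop:lattice}
Let $k\geq2$, $m\geq1$ and $m_1,\dots,m_n\geq0$ be integers such that
\[
m_1+\dots+m_n\leq m,\qquad k\max_im_i\leq m.
\]
Let $\Sigma$ be a compact $C^2$ hypersurface, $U$ an open ball centered at the origin, and $b>0$. Suppose that, for some $c>0$ and all large integers $N$, the set $\Sigma\cap\frac12U$ contains at least $cN^{bm}$ points of $N^{-m_1}\Z\times\dots\times N^{-m_n}\Z$.

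Then for every $\eps>0$ there are $R>1/\eps$ and a smooth map $\Psi:\R^n\to\R^n$, supported in $U$ and with $\|\Psi\|_{C^k}<\eps$, such that $\Sigma'=(\mathrm{id}+\Psi)(\Sigma)$ satisfies $C_{\Sigma'}(R)>R^{b-\eps}$. The function $g$ witnessing this inequality can be taken supported in $U$.
\end{proposition}

\begin{proof}
Fix a large integer $J$, and put $s=\lceil J^{2/3}\rceil$. Let $K$ be a much larger integer, and set
\[
N=K^J,\qquad R=K^{mJ+k+2+s}.
\]
Implicit constants in this proof may depend on everything except $K$.

Let $\Gamma=\{(i,j):1\leq i\leq n,\ 1\leq j\leq m_iJ\}$, ordered first by $j$ and then by $i$. The convex function $t\mapsto kt+\sum_i(m_iJ-t)_+$ is at most $mJ$ at both ends of $[0,J\max_im_i]$. Evaluating it at $t=j-1$, we find that
\begin{equation}\label{eq:count}
\#\{\nu\in\Gamma:\nu\geq(i,j)\}\leq mJ-k(j-1)\qquad\text{for }(i,j)\in\Gamma.
\end{equation}
Let $y_{ij}$ be independent random vectors, uniformly distributed in the unit ball. With $\mathbf e_i$ the standard basis, put $u_{ij}=K^{-j}\mathbf e_i+K^{-kj-2}y_{ij}$. For $a\in\Z^\Gamma$, write
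\[
\xi(a)=\sum a_{ij}K^{-j}\mathbf e_i,\qquad u(a)=\sum a_{ij}u_{ij}.
\]

\emph{Step 1: projections.} We claim that the $y_{ij}$ can be chosen so that, for every unit vector $v$,
\begin{equation}\label{eq:proj}
\#\{a\in\Z^\Gamma:\|a\|_\infty<K,\ |u(a)\cdot v|\leq1/R\}\leq(2K)^s.
\end{equation}
There is a constant $C_0$ such that $|u(a)|\leq C_0$ whenever $\|a\|_\infty\leq2K$. Call $(i,j)$ \emph{bad} for $v$ if some such $a$ has its first nonzero entry at $(i,j)$ and satisfies $|u(a)\cdot v|\leq(C_0+2)/R$.

This event depends only on the vectors $y_\nu$ with $\nu\geq(i,j)$. The variable $y_{ij}\cdot v$ has bounded density. By \eqref{eq:count}, the probability of the event, conditional on the vectors $y_\nu$ with $\nu>(i,j)$, is
\[
\les K^{mJ-k(j-1)}K^{kj+2}R^{-1}=K^{-s}.
\]
Successive conditioning shows that at least $s$ indices are bad for $v$ with probability $O(K^{-s^2})$. For large $J$ we have $R^{n-1}\leq K^{s^2-1}$. So there is an outcome in which fewer than $s$ indices are bad for each vector in a $1/R$-net of the sphere. Fix this outcome.

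Given $v$, choose $v'$ in the net with $|v-v'|\leq1/R$. The first index at which two distinct elements of the set in \eqref{eq:proj} differ is bad for $v'$. An element of that set is thus determined by its entries at the bad indices. This proves \eqref{eq:proj}.

\emph{Step 2: the hypersurface.} By expansion in base $K$, the lattice points in $U$ are covered by $O(1)$ translates of $\{\xi(a):0\leq a_{ij}\leq K/4\}$. Hence there are a point $\zeta_0$ and a set $\mathcal A$ of such digit vectors with
\[
\#\mathcal A\gtrsim N^{bm},\qquad\zeta_0+\xi(a)\in\Sigma\cap\tfrac12U\quad(a\in\mathcal A).
\]
On this finite set, define $\Psi(\zeta_0+\xi(a))=u(a)-\xi(a)$. If $a,a'\in\mathcal A$ first differ at $(i,j)$, then $|\xi(a)-\xi(a')|\geq K^{-j}/2$, while the values of $\Psi$ differ by $O(K^{-kj-1})$. Therefore
\[
|\Psi(\zeta)|\les K^{-1},\qquad|\Psi(\zeta)-\Psi(\zeta')|\les K^{-1}|\zeta-\zeta'|^k
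\]
on this set.

Extend $\Psi$ by Whitney's construction \cite[Chapter VI]{St}: assign to each Whitney cube of the complement the value at a nearest point of the set, and use the associated partition of unity. The extension is constant near each point of the set, so it is smooth. At distance $\delta$ from the set, its derivatives of order $1\leq r\leq k$ are $O(K^{-1}\delta^{k-r})$. After multiplication by a fixed cutoff equal to $1$ on $\frac12U$, it is supported in $U$ and $\|\Psi\|_{C^k}\les K^{-1}$.

For large $K$, the map $\mathrm{id}+\Psi$ is a diffeomorphism. The hypersurface $\Sigma'$ contains all the points $\zeta_0+u(a)$, $a\in\mathcal A$, and their mutual distances are much larger than $1/R$.

\emph{Step 3: the weight.} Let $F(t)=\sum_{|j|<K}(1-|j|/K)e^{2\pi ijt}\geq0$ be the Fej\'er kernel. Choose a smooth even $\varphi\geq0$, supported in the unit ball, with $\widehat\varphi\geq0$ everywhere and $\widehat\varphi\geq1$ on $B(0,2)$. Put
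\[
w(x)=\varphi(x/R)\prod_{\nu\in\Gamma}F(u_\nu\cdot x).
\]
On a line with direction $v$, we can majorize $\varphi(x/R)$ by a nonnegative function with integral $O(R)$ and Fourier support in $[-1/R,1/R]$. Expanding the product and using \eqref{eq:proj}, we get
\[
\sup_\ell Xw(\ell)\les RK^s.
\]
Also, $\widehat w\geq0$ everywhere, and $\widehat w\gtrsim R^n$ within distance $2/R$ of $u(a)-u(a')$ for all $a,a'\in\mathcal A$. Let $g$ be the indicator function of the part of $\Sigma'$ within $1/R$ of the points $\zeta_0+u(a)$. Then $\|g\|_2^2\sim R^{-d}\#\mathcal A$, and
\[
\int_{B_R}|Eg|^2w=\iint\widehat w(\zeta-\zeta')g(\zeta)g(\zeta')\,d\sigma(\zeta)\,d\sigma(\zeta')\gtrsim R^{n-2d}(\#\mathcal A)^2.
\]
It follows that $C_{\Sigma'}(R)\gtrsim K^{-s}\#\mathcal A\gtrsim K^{bmJ-s}$. Since $s=o(J)$, taking first $J$ and then $K$ large gives $C_{\Sigma'}(R)>R^{b-\eps}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:Ck}}\label{sec:final}

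We use invertible affine changes of the frequency variable freely. The dual changes of the spatial variable preserve lines and the relation $\ell\perp\supp g$, and they alter $R$ and the norms involved by bounded factors.

\subsection{Proof of Theorem \ref{thm:main}(a)}
Fix $\eps>0$, and let $\eps_0$ be small enough for every case of Theorem \ref{thm:weighted}. The second derivatives of $\Sigma$ are continuous. So each $\zeta\in\Sigma$ has a neighborhood that, after an affine change of variables, lies in the graph of some $\phi\in\F(M,\eps_0)$. If $\beta(\zeta)<1$, we can take $M$ as in Section \ref{sec:weighted}, with $1-\gamma/2=\beta(\zeta)$. By compactness, we may assume that $g\neq0$ is supported in one such neighborhood.

Let $N^2\sim R$, and put $f(x)=\psi(x_n/N^2)Eg(x)$. Here $\psi$ is a fixed Schwartz function with Fourier support in $[-1,1]$, chosen so that $|f|\geq|Eg|$ on $B_R$. Then $f$ is $N$-admissible and $\|f\|_2^2\les R\|g\|_2^2$. With $\widetilde w=w*\omega$, the first bound in \eqref{eq:const} gives
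\[
\int_{B_R}|Eg|^2w\les\int|f|^2\widetilde w.
\]
Put $\mathcal X=\sup_{\ell\perp\supp g}Xw(\ell)$. Then $X\widetilde w(\ell)\les\mathcal X$ for $\ell\perp\supp g$. As $\widetilde w$ varies by a bounded factor on unit balls, also $\|\widetilde w\|_\infty\les\mathcal X$. This settles the case $\beta(\zeta)=1$.

If $\theta\in\Theta(r)$ and $f_\theta\neq0$, then some $\xi\in\theta$ corresponds to a point of $\supp g$. The projection of any $T\parallel T_\theta$ along $\n(\xi)$ has measure $O(r^d)$. Hence $\int_T\widetilde w^q\les r^d\mathcal X^q$, and so $r^{2/q}[\widetilde w]_{q,r}\les\mathcal X$. Theorem \ref{thm:weighted} now gives the required bound, with the factor $R^{1-\gamma/2+\eps}$.

\subsection{Proof of Theorem \ref{thm:main}(b)}
We use a Baire category argument, as in \cite{Fe}. Definite and Lorentzian forms are stable under perturbation. A semidefinite form with one-dimensional kernel can only become definite or Lorentzian, or keep its type. Hence $\beta$ is upper semicontinuous on the space of embeddings. It takes finitely many values, so the interiors $\mathcal U_b$ of the sets $\{\beta=b\}$ have dense union.

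For $j\geq1$, let
\[
\mathcal G_{b,j}=\{\Sigma\in\mathcal U_b:C_\Sigma(R)>R^{b-1/j}\text{ for some }R>j\}.
\]
This set is open. Indeed, bounded weights suffice in the definition of $C_\Sigma(R)$, and for a fixed bounded $w$ and a fixed $g$ on $\mathcal M$, both sides of the defining inequality depend continuously on the embedding. By part (a), $\alpha=\beta$ on $\bigcap_j\bigcup_b\mathcal G_{b,j}$. It remains to show that $\mathcal G_{b,j}$ is dense in $\mathcal U_b$.

Let $\Sigma\in\mathcal U_b$, and choose $\zeta$ with $\beta(\zeta)=b$. Write $\Sigma$ as a graph near $\zeta$. At an interior point close to $\zeta$, take the quadratic polynomial that has the same value and gradient as the graph, and the Hessian of the graph at $\zeta$. Gluing in this polynomial on a sufficiently small ball is an arbitrarily small $C^2$ perturbation.

After an affine change of variables, we may thus assume that near the origin $\Sigma$ is the graph of a quadratic form $\mathfrak q$ of the same type as $\mathrm{II}_\zeta$. We apply Proposition \ref{prop:lattice} with $k=2$ and a small ball $U$. Any $m_i$ not specified below is zero.

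If $b=1$, choose coordinates in which $\mathfrak q$ vanishes on the $(\xi_1,\xi_2)$-plane. Take $m_1=m_2=1$ and $m=2$. There are $\gtrsim N^2=N^{bm}$ lattice points on the graph.

If $b=\frac{n-1}n$, take $l=d-1$ and $\mathfrak q=\xi_1^2+\dots+\xi_l^2$. If $\mathrm{II}_\zeta$ is Lorentzian, take $l=d-2$ and $\mathfrak q=\xi_1^2+\dots+\xi_l^2+\xi_{d-1}\xi_d$. In both cases $b=\frac{l+1}{l+2}$, and $\mathfrak q=\xi_1^2+\dots+\xi_l^2$ on the span of the first $l+1$ coordinate vectors. Put
\[
m_1=\dots=m_l=1,\qquad m_{l+1}=l+2,\qquad m_n=2,\qquad m=2l+4.
\]
Over this span, the graph contains $\gtrsim N^{2l+2}=N^{bm}$ lattice points.

If $\mathrm{II}_\zeta$ is definite and $n\geq3$, take $\mathfrak q=|\xi|^2$, $m_1=\dots=m_d=1$, $m_n=2$ and $m=d+2$. There are $\gtrsim N^d=N^{bm}$ lattice points on the graph.

In each of these cases, the proposition gives elements of $\mathcal G_{b,j}$ arbitrarily close to $\Sigma$. The only case left is $n=2$ and $b=1/3$. There we use the theorem of Cairo and Zhang that every compact $C^2$ curve has arbitrarily small $C^2$ perturbations with $\alpha\geq1/3$; see \cite[Theorem 1.3]{CZ} and \cite[Theorem 1.1]{Fe}. This completes the proof.

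\subsection{Proof of Theorem \ref{thm:Ck}}
Passing to a disc of lower dimension if necessary, we may assume that $z\leq k$. Choose disjoint balls $U_1,U_2,\dots$ centered at relative interior points of the disc. In each ball, apply Proposition \ref{prop:lattice} with the first $z$ coordinate axes along the disc, and with
\[
m_1=\dots=m_z=1,\qquad m_{z+1}=\dots=m_n=0,\qquad m=k,\qquad b=z/k.
\]
Using $2^{-j}\eps$ in place of $\eps$, we obtain maps $\Psi_j$ supported in $U_j$ and radii $R_j\to\infty$. The sum $\Psi=\sum_j\Psi_j$ is a $C^k$ map with $\|\Psi\|_{C^k}<\eps$. Let $\Sigma$ be the image of the given hypersurface under $\mathrm{id}+\Psi$. Inside $U_j$ it agrees with the image under $\mathrm{id}+\Psi_j$, and the $j$th test function is supported there. Hence $C_\Sigma(R_j)>R_j^{z/k-2^{-j}\eps}$ for every $j$, and $\alpha(\Sigma)\geq z/k$.

\end{document}
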